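\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\MMb}{\overline{\mathcal M}}
\newcommand{\Mt}{\widetilde{M}}

\begin{document}

\title[Finite anabelian rigidity and twisted moduli spaces]
{Finite anabelian rigidity and holomorphic convexity for twisted moduli
spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperbolic curve over a finitely generated field of
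characteristic zero is determined, among all hyperbolic curves over that field,
by the outer Galois action on a single finite quotient of its geometric
fundamental group. We also prove the Shafarevich conjecture on holomorphic
convexity for the moduli stack of stable pointed curves with ramification $p$
along the boundary, for every odd $p\geq 5$, as asked by Eyssidieux and Funar.
Both proofs use local systems which extend across the boundary of a finite
cover of moduli space and still detect the moduli of stable curves there.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

Let $\Sigma=\Sigma_g^n$ be the oriented surface of genus $g$ with $n$
punctures, where $2g-2+n>0$. We write $\pi$ for its fundamental group,
$\Mod(\Sigma)$ for its mapping class group and $\PMod(\Sigma)$ for the subgroup
fixing each puncture. Given a prime $\ell$, set
\[
\pi^{(0)}=\pi,\qquad \pi^{(m+1)}=[\pi^{(m)},\pi^{(m)}]\,(\pi^{(m)})^{\ell}.
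\]
The quotients $\pi/\pi^{(m)}$ are finite $\ell$-groups. The kernels
\[
\Gamma(m)=\ker\bigl(\Mod(\Sigma)\to\Out(\pi/\pi^{(m)})\bigr)
\]
define a tower of Teichm\"uller level structures over the moduli space of
curves.

The same finite groups carry Galois actions. Let $K$ be a field of
characteristic zero. A \emph{hyperbolic curve} $X$ over $K$ is the complement
of a reduced divisor of degree $n$ in a smooth projective geometrically
connected curve of genus $g$, with $2g-2+n>0$. Let $\Delta_X$ be the maximal
pro-$\ell$ quotient of $\pi_1(X_{\overline K})$, and let
$\Delta_X(m)\cong\pi/\pi^{(m)}$ be its quotient by the $m$-th term of the
Frattini series. There are outer actions
\[
\Gal(\overline K/K)\to\Out(\Delta_X)\to\Out(\Delta_X(m)).
\]
We call an isomorphism $\Delta_X\to\Delta_Y$, or $\Delta_X(m)\to\Delta_Y(m)$,
\emph{equivariant} if it intertwines the outer actions.

Grothendieck conjectured that, for finitely generated $K$, the geometric
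fundamental group with its outer Galois action determines $X$. This was proved
by Nakamura in genus zero \cite{Na}, by Tamagawa for affine curves \cite{Ta},
and in general by Mochizuki \cite{Mo}, who showed that $\Delta_X$ suffices.
There are refinements using nilpotent or solvable quotients \cite{Mo,Ya}. These
quotients are infinite. Our first theorem says that a finite one is enough.

\begin{theorem}\label{thm:anab}
Let $K$ be a finitely generated field of characteristic zero, $X$ a hyperbolic
curve over $K$ and $\ell$ a prime. There is an integer $m$ with the following
property: if $Y$ is any hyperbolic curve over $K$ admitting an equivariant
isomorphism $\Delta_X(m)\to\Delta_Y(m)$, then $Y$ is isomorphic to $X$ over
$K$.

Moreover, given $m_1$, one can choose $m\geq m_1$ so that every such
isomorphism agrees on $\Delta_X(m_1)$, up to an inner automorphism, with one
induced by a $K$-isomorphism $X\to Y$.
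\end{theorem}

No assumption is made on the height of $Y$ or on its places of bad reduction.
This is why the statement is not a formal consequence of \cite{Mo}. Indeed it
fails over $\ell$-adic fields, where Mochizuki's theorem holds (see
\S\ref{sec:remarks}). Nor can one apply Faltings' finiteness theorem to the
curves $Y$, since the action on a finite quotient may be unramified at a place
of bad reduction.

We attach to $Y$ instead a Prym variety which does not degenerate when $Y$
does. Its existence comes from finite covers of surfaces whose homology is not
spanned by lifts of simple closed curves. Such covers were found by Koberda and
Santharoubane \cite{KS} for integral homology, and by Malestein and Putman
\cite{MP} and Klukowski \cite{Kl} for rational homology; see also \cite{BPS}.
Replacing a curve by an abelian variety built from one of its covers is in the
spirit of the Kodaira--Parshin construction. For one-dimensional moduli, the
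use of ramification at the boundary to dispense with a bound on bad reduction
goes back to Darmon and Granville \cite{DG}.

Our second result concerns the complex geometry of compactifications which
ramify along the boundary. Let $\mathbf k$ assign a positive integer to each
$\PMod(\Sigma)$-orbit of essential simple closed curves, and let
$\Mod(\Sigma)[\mathbf k]$ be generated by the corresponding powers of Dehn
twists. Eyssidieux and Funar \cite{EF1} studied the smooth proper
Deligne--Mumford stack $\MMb_g^n[\mathbf k]$ obtained from the stack of stable
curves by ramifying with these orders along the boundary divisors. Its moduli
space is $\Mb_g^n$ and its fundamental group is
$\PMod(\Sigma)/\Mod(\Sigma)[\mathbf k]$. We denote by $\Mt_g^n[\mathbf k]$ the
moduli space of its universal covering stack, which is a normal complex space.
We write $[p]$ when all the weights equal $p$.

In \cite{EF1} the Shafarevich conjecture on holomorphic convexity is proved for
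most of the Bogomolov--Katzarkov surfaces \cite{BK}, which map to these stacks.
It is left open for the stacks themselves. Counterexamples to the general
conjecture have since been announced \cite{OAI}.

\begin{theorem}\label{thm:stein}
Let $2g-2+n>0$.

If $p\geq7$ is odd, then $\Mt_g^n[p]$ is Stein. More generally,
$\Mt_g^n[\mathbf k]$ is Stein if all the entries of $\mathbf k$ are divisible
by such a $p$.

The space $\Mt_g^n[5]$ is holomorphically convex.
\end{theorem}

The type $(0,5)$ is among the Hirzebruch surfaces studied in \cite{Ey2}. The
closest earlier work is \cite{EF2}. There Eyssidieux and Funar apply a theorem
of Gibney, Keel and Morrison to a Shafarevich morphism, in order to control
algebraic families of smooth curves. We borrow that idea. What has to be added
is the treatment of the boundary strata, and above all of their rational
components, to which the theorem of Gibney, Keel and Morrison does not apply.

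\medskip

Section 2 collects the published results that we use. In section 3 we build a
cyclic cover $\Sigma_1\to\Sigma_0$ of finite covers of $\Sigma$ in which no
lift of a simple closed curve splits. In section 4 we show that its Prym
variety extends over the compactified level structure, and we compute its Hodge
class. Theorem \ref{thm:anab} is deduced in section 5. Section 6 studies
quantum representations along the boundary strata and proves Theorem
\ref{thm:stein}. It ends with the questions that our arguments leave open.

\section{Compactified covers of the moduli space}

\subsection{Conventions}

We denote by $\mathcal T$ the Teichm\"uller space of $\Sigma$. Divisor classes
have rational coefficients. On $\MMb_g^n$ we have the Hodge class $\lambda$,
the boundary class $\delta=\sum_j\delta_j$, the sum $\psi=\sum_a\psi_a$ of the
cotangent classes, and the push-forward $\kappa$ of the square of the
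logarithmic relative dualizing sheaf. Mumford's relation
\cite[Ch.~XIII]{ACG} reads
\begin{equation}\label{eq:mumford}
12\lambda=\kappa+\delta-\psi .
\end{equation}
The class $\kappa$ is ample \cite{Co}.

A stable curve is obtained by pinching a multicurve of $\Sigma$. The local
monodromy group at the corresponding boundary point is a subgroup of
$\Mod(\Sigma)$ in which the Dehn twists along that multicurve generate a
subgroup of finite index.

The closures of the one-dimensional strata of $\Mb_g^n$ are called
\emph{F-curves}. Along an F-curve exactly one component varies. We say that the
F-curve is \emph{spherical} if this component has type $(0,4)$. Otherwise it
has type $(1,1)$.

\subsection{Arithmetic results}

\begin{theorem}[Faltings \cite{Fa}]\label{thm:faltings}
Let $R$ be a domain which is finitely generated and smooth over $\Z$, with
fraction field $L$. Up to isomorphism, there are finitely many abelian
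varieties over $L$ of given dimension, with a polarization of given degree,
having good reduction at every height one prime of $R$.
\end{theorem}

\begin{theorem}[Mochizuki {\cite[Thm.~A]{Mo}}]\label{thm:mochizuki}
Let $X,Y$ be hyperbolic curves over a finitely generated field $K$ of
characteristic zero. Then $K$-isomorphisms $X\to Y$ correspond bijectively to
equivariant isomorphisms $\Delta_X\to\Delta_Y$ modulo inner automorphisms.
\end{theorem}

The statement in \cite{Mo} uses the extension of $\Gal(\overline K/K)$ by
$\Delta_X$. Since $\Delta_X$ has trivial center, this extension is equivalent
to the outer action.

\subsection{Geometric results}

\begin{theorem}[Eyssidieux \cite{Ey1}; see also \cite{DYK}]\label{thm:eys}
Let $Y$ be a complex projective variety with quotient singularities. Let
$H\subset\pi_1(Y)$ be the intersection of the kernels of all semisimple complex
representations of a given rank. The covering $Y_H$ with fundamental group $H$
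is holomorphically convex. Its Cartan--Remmert reduction descends to a morphism
$sh\colon Y\to Sh$ with connected fibers onto a normal projective variety. An
irreducible curve is contracted by $sh$ if and only if the fundamental group of
its normalization has finite image in $\pi_1(Y)/H$.
\end{theorem}

This is proved in \cite{Ey1} for smooth $Y$. The case of quotient singularities
follows, because a resolution has the same fundamental group
\cite[Thm.~7.8]{Ko}.

\begin{theorem}[Gibney--Keel--Morrison {\cite[Thm.~0.9]{GKM}}]\label{thm:gkm}
Let $D$ be a nonzero nef class on $\Mb_h^s$, with $h\geq1$. Then $D$ has
positive degree on every irreducible curve meeting $M_h^s$, unless one of the
following holds:
\begin{enumerate}
\item $h\geq2$ and $D$ is pulled back by a map forgetting a point;
\item $h=1$ and $D$ is a sum of classes pulled back from $\Mb_1^{I}$ and
$\Mb_1^{J}$, for a partition of the markings into nonempty sets $I,J$.
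\end{enumerate}
\end{theorem}

\begin{theorem}[Le Barz \cite{LB}]\label{thm:lebarz}
Let $f\colon S'\to S$ be a holomorphic map of complex spaces, with $S$ Stein.
Suppose that every point of $S$ has a neighborhood $U$ such that each connected
component of $f^{-1}(U)$ is finite over $U$. Then $S'$ is Stein.
\end{theorem}

\section{Covers in which no simple closed curve splits}

The prime $\ell$ is fixed until the end of section 5. We call an element of
$\pi$ \emph{simple} if it is nontrivial and freely homotopic to a simple closed
curve. Loops around punctures are included. For such a $\gamma$, let
$o(\gamma)$ be its order in $\pi/\pi^{(3)}$. This number only depends on the
topological type of the curve.

\subsection{Detecting simple elements in an abelian group}

\begin{lem}\label{lem:simple}
A simple element $\gamma$ does not lie in $\pi^{(2)}$. If $o'$ is its order
modulo $\pi^{(2)}$, then $\gamma^{o'}\notin\pi^{(3)}$. In particular
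$o(\gamma)=\ell o'$.
\end{lem}

\begin{proof}
If the class of $\gamma$ in $H_1(\Sigma,\Z)$ is nonzero, it is primitive, and
$\gamma\notin\pi^{(1)}$. Otherwise, after applying an automorphism of $\pi$, we
have $\gamma=[a_1,b_1]\cdots[a_h,b_h]$ in standard generators. Here
$1\leq h\leq g$, and $h<g$ if $n=0$. Let $x,y$ be the usual generators of the
Heisenberg group over $\F_\ell$, whose second Frattini subgroup is trivial.
Send $(a_1,b_1)$ to $(x,y)$. If $n=0$, also send $(a_g,b_g)$ to $(y,x)$. Send
the other $a_i,b_i$, and $n-1$ of the peripheral generators when $n>0$, to $1$.
This defines a homomorphism mapping $\gamma$ to $[x,y]\neq1$. Hence
$\gamma\notin\pi^{(2)}$.

Put $z=\gamma^{o'/\ell}$ and $N=\langle z\rangle\pi^{(2)}$. The abelianization
of $N$ is free, so the map $N\to N/\pi^{(2)}\cong\Z/\ell$ lifts to
$u\colon N\to\Z$. Then $u/\ell$ induces a homomorphism
$\pi^{(2)}\to\Z/\ell$. It kills $\pi^{(3)}$ and takes the nonzero value
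$u(z)$ on $z^\ell=\gamma^{o'}$.
\end{proof}

Let $V=H_1(\pi^{(2)},\F_\ell)$. The class $[y]\in H_1(\pi^{(2)},\Z)$ of an
element $y\in\pi^{(3)}$ is divisible by $\ell$. We can therefore define a
homomorphism
\[
\phi\colon\pi^{(3)}\to V,\qquad \phi(y)=\tfrac1\ell[y]\bmod\ell .
\]

\begin{lem}\label{lem:phi}
We have $\phi(\gamma^{o(\gamma)})\neq0$ for every simple $\gamma$. Moreover
$\phi$ factors through a free group.
\end{lem}

\begin{proof}
The element $\phi(\gamma^{\ell o'})$ is the class of $\gamma^{o'}$ in $V$. It
is nonzero by Lemma \ref{lem:simple}.

If $n>0$, the group $\pi^{(3)}$ is free. Let $n=0$. The coordinates of $\phi$
are the reductions of the integral classes $u/\ell$ on $\pi^{(3)}$, for
$u\in H^1(\pi^{(2)},\Z)$. The cup product of two such classes, evaluated on the
fundamental class, is an integer multiple of $[\pi^{(2)}:\pi^{(3)}]/\ell^2$.
This is divisible by $\ell$, since $\dim V\geq4$. Thus the coordinates of
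$\phi$ lie in a Lagrangian subspace of $H^1(\pi^{(3)},\F_\ell)$. The mapping
class group of a closed surface surjects onto the symplectic group over
$\F_\ell$, which is transitive on Lagrangians. So this Lagrangian consists of
the classes which extend to some handlebody, and $\phi$ factors through the
fundamental group of that handlebody.
\end{proof}

\subsection{The cyclic cover}

The next proposition is a variant of the constructions in \cite{MP,Kl}. The
idea of evaluating a form without nontrivial zeros on a high power of a unit in
a truncated algebra is taken from these papers. We need exact control of the
orders of simple elements, so we give the proof.

\begin{prop}\label{prop:covers}
Let $d\geq\dim V$ be a power of $\ell$. There are an integer $r$ and subgroups
$\pi^{(r)}\subset K_1\subset K_0\subset\pi$, with $K_1$ normal of index $\ell$
in $K_0$, such that for every simple $\gamma$ we have
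\[
\langle\gamma\rangle\cap K_i=\langle\gamma^{\,\ell^i d\,o(\gamma)}\rangle,
\qquad i=0,1.
\]
\end{prop}

\begin{proof}
Put $q=\ell^d$ and choose an $\F_\ell$-linear embedding $V\subset\F_q$. Let
$\mathcal R$ be the twisted polynomial ring over $\F_q$ with $ta=a^\ell t$,
modulo $t^{d+1}$. Then $U=1+t\mathcal R$ is a finite $\ell$-group, and
$C=1+\F_qt^d$ is a central subgroup. The coefficient of $t$ is a surjective
homomorphism $U\to\F_q$. By Lemma \ref{lem:phi}, $\phi$ lifts to a homomorphism
$\Phi\colon\pi^{(3)}\to U$.

If $x=at+\cdots$ and $k\leq d$ is a power of $\ell$, then
\[
(1+x)^k=1+x^k=1+a^{1+\ell+\cdots+\ell^{k-1}}t^k+\cdots .
\]
For $a\neq0$ it follows that $1+x$ has order $d$ in $U/C$, and that
\[
(1+x)^d=1+N_{\F_q/\F_\ell}(a)\,t^d .
\]
Choose an $\F_\ell$-linear map $\F_q\to\F_\ell$ sending $1$ to $1$, and view it
as a character $\tau$ of $C$. Then $\tau((1+x)^d)=N_{\F_q/\F_\ell}(a)\neq0$.

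Set $K_0=\Phi^{-1}(C)$ and $K_1=\Phi^{-1}(\ker\tau)$. These groups contain
$\pi^{(r)}$ for large $r$, because $U$ is an $\ell$-group. The formulas follow
by taking $1+x=\Phi(\gamma^{o(\gamma)})$, for which $a\neq0$ by Lemma
\ref{lem:phi}.
\end{proof}

Let $\Sigma_1\to\Sigma_0\to\Sigma$ be the corresponding covers, and let
$\overline\Sigma_i$ be the closed surface obtained by filling in the punctures.
Conjugates of simple elements are simple. Hence \emph{every} component of the
preimage in $\Sigma_i$ of a simple closed curve $\gamma$ has degree
$\ell^id\,o(\gamma)$ over $\gamma$. In particular, each component in $\Sigma_1$
is preserved, with its orientation, by the deck group of $\Sigma_1\to\Sigma_0$.

\section{Prym varieties on compactified level structures}

\subsection{The period map}

Write $o_j$ for the value of $o$ on the curve pinched along $\delta_j$, and
$o'_a$ for its value on a loop around the $a$-th puncture. The class
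\[
E=\sum_j o_j^{-2}\,\delta_j-\sum_a (o'_a)^{-2}\,\psi_a
\]
does not depend on $d$. Since $\kappa$ is ample, we can fix $d$ in Proposition
\ref{prop:covers} so large that
\begin{equation}\label{eq:ample}
\kappa-\frac{1}{\ell d^2}\,E\quad\text{is ample on }\Mb_g^n .
\end{equation}
Let $K_0,K_1,r$ be given by that proposition, and let $m\geq r+2$. Set
\[
\Lambda=\ker\bigl(H_1(\overline\Sigma_1,\Z)\to H_1(\overline\Sigma_0,\Z)\bigr).
\]
This is the orthogonal complement of the classes invariant under the deck group
of $\Sigma_1\to\Sigma_0$. For each complex structure on $\Sigma$ it is the
lattice of the Prym variety of $\overline\Sigma_1\to\overline\Sigma_0$,
polarized by the intersection form. We obtain a holomorphic map
$\mathcal T\to\mathfrak H$ to a Siegel space.

\begin{lem}\label{lem:action}
The group $\Gamma(m)$ is torsion-free. It acts on $\Lambda$, trivially modulo
$\ell^2$, in such a way that $\mathcal T\to\mathfrak H$ is equivariant. Every
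power of a Dehn twist which lies in $\Gamma(m)$ acts trivially on $\Lambda$.
\end{lem}

\begin{proof}
We use Serre's lemma: a periodic orientation preserving homeomorphism of a
surface of negative Euler characteristic is trivial if it acts trivially on
homology modulo $\ell^2$. Observe that $H_1(\pi^{(r)},\Z/\ell^2)$ and
$H_1(K_1,\Z/\ell^2)$ are subquotients of $\pi/\pi^{(m)}$.

An element $f\in\Gamma(m)$ has a representative $\tilde f\in\Aut(\pi)$ acting
trivially on $\pi/\pi^{(m)}$. Two representatives differ by conjugation by an
element $x$ which is central modulo $\pi^{(m)}$. The deck transformation
defined by $x$ acts trivially on $H_1(\pi^{(r)},\Z/\ell^2)$, so
$x\in\pi^{(r)}\subset K_1$. Thus $f$ has canonical compatible lifts to
$\Sigma_0$, to $\Sigma_1$ and to the cover defined by $\pi^{(r)}$. They give
the action on $\Lambda$ and the equivariance. The action is trivial modulo
$\ell^2$, because $\Lambda$ is a direct summand of
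$H_1(\overline\Sigma_1,\Z)$. By Minkowski's lemma its image is therefore
torsion-free.

If $f$ has finite order, it is represented by a periodic homeomorphism. Its
canonical lift to the cover defined by $\pi^{(r)}$ is then periodic, hence
trivial by Serre's lemma. So $f=1$.

Finally, $T_\gamma^{\ell d\,o(\gamma)}$ has a lift to $\Sigma_1$ which is the
product of the twists along all components of the preimage of $\gamma$. The
homology classes of these components are invariant under the deck group of
$\Sigma_1\to\Sigma_0$, so they are orthogonal to $\Lambda$. Hence this
multitwist acts trivially on $\Lambda$. It commutes with the deck
transformations of $\Sigma_1\to\Sigma$, and any two lifts of a mapping class
differ by such a transformation. Consequently the canonical lift of some
nonzero power of $T_\gamma$ acts trivially on $\Lambda$. The last claim follows
since the image of $\Gamma(m)$ is torsion-free.
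\end{proof}

Let $\mathcal A$ be the moduli scheme of abelian varieties of dimension
$\frac12\operatorname{rk}\Lambda$, with a polarization of the degree given by
$\Lambda$ and a basis of the $\ell^2$-torsion. It is a fine moduli scheme,
quasi-projective over $\Q$. Lemma \ref{lem:action} gives a holomorphic map
\[
P\colon\Gamma(m)\backslash\mathcal T\to\mathcal A(\C).
\]
Let $Z$ be the normalization of $\Mb_g^n/S_n$ in
$\Gamma(m)\backslash\mathcal T$. It is a normal projective variety.

\begin{lem}\label{lem:extend}
The map $P$ extends to a morphism $Z\to\mathcal A_\C$.
\end{lem}

\begin{proof}
Let $W$ be a small connected neighborhood of a boundary point of $Z$, and let
$W^\circ$ be the complement of the boundary in $W$. The image of
$\pi_1(W^\circ)$ in $\Gamma(m)$ has a subgroup of finite index generated by
powers of Dehn twists. By Lemma \ref{lem:action} it acts on $\Lambda$ through a
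finite group, hence trivially. So $P$ lifts to a map $W^\circ\to\mathfrak H$.

Realize $\mathfrak H$ as the set of symmetric matrices of operator norm less
than $1$. As $W$ is normal, the lift extends holomorphically to $W$, with norm
at most $1$. The norm is plurisubharmonic and is less than $1$ on $W^\circ$. By
the maximum principle it is less than $1$ everywhere. Thus $P$ extends
holomorphically to $Z$. The extension is algebraic by Chow's theorem.
\end{proof}

\subsection{The Hodge class}

\begin{prop}\label{prop:finite}
The morphism $P\colon Z\to\mathcal A_\C$ is finite.
\end{prop}

\begin{proof}
The stack of admissible covers with group $\pi/\pi^{(r)}$ is proper
\cite{ACV}. We can therefore choose a surjective morphism $Z'\to Z$ from a
smooth connected projective variety, with the following properties. The
preimage of the boundary is a normal crossing divisor. Over $Z'$ there are a
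family $\mathcal C$ of stable $n$-pointed curves and admissible covers
\[
\mathcal C_1\to\mathcal C_0\to\mathcal C
\]
extending the families of covers $\overline\Sigma_1\to\overline\Sigma_0$. The
preimages of the marked points are unions of sections, and we mark all of them.
Then each $\mathcal C_i$ is a family of stable pointed curves. We denote its
classes on $Z'$ by $\lambda(\mathcal C_i)$, $\kappa(\mathcal C_i)$, and so on.

The Hodge bundle of $\mathcal C_i$ is the canonical extension of its
restriction to the smooth locus. Canonical extensions respect direct sums of
variations of Hodge structure. The Prym summand has trivial local monodromy, so
its canonical extension is given by Lemma \ref{lem:extend}. Hence the Hodge
class of $\mathcal A$ pulls back to
$\lambda(\mathcal C_1)-\lambda(\mathcal C_0)$.

Let $N_i$ be the degree of $\mathcal C_i$ over $\mathcal C$, so that
$N_1=\ell N_0$. The logarithmic dualizing sheaf of $\mathcal C_i$ is the
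pull-back of that of $\mathcal C$. This gives
$\kappa(\mathcal C_i)=N_i\kappa$.

Consider a node $xy=t$ of type $j$, and put $e=\ell^id\,o_j$. By Proposition
\ref{prop:covers} there are $N_i/e$ nodes above it, each with an equation
$uv=s$ where $s^e=t$. They contribute $N_ie^{-2}\delta_j$ to
$\delta(\mathcal C_i)$. Similarly, put $e=\ell^id\,o'_a$. There are $N_i/e$
sections above the $a$-th one, each with cotangent class $\psi_a/e$. They
contribute $N_ie^{-2}\psi_a$ to $\psi(\mathcal C_i)$. Relation
\eqref{eq:mumford} for $\mathcal C_i$ now gives
\[
12\lambda(\mathcal C_i)=N_i\bigl(\kappa+(\ell^id)^{-2}E\bigr).
\]
Taking the difference, we find
\[
12\bigl(\lambda(\mathcal C_1)-\lambda(\mathcal C_0)\bigr)
=N_0(\ell-1)\Bigl(\kappa-\frac1{\ell d^2}E\Bigr).
\]
Every irreducible curve in $Z$ is the image of a curve in $Z'$, and the latter
is not contracted in $\Mb_g^n$. By \eqref{eq:ample}, the Hodge class of
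$\mathcal A$ has positive degree on it. So $P$ contracts no curve.
\end{proof}

\section{Using Prym varieties for Grothendieck's conjecture}

\subsection{Curves with trivial Galois action at a finite level}

\begin{prop}\label{prop:points}
Given $(g,n)$ and $\ell$, there is an integer $m_0$ with the following
property. For $m\geq m_0$ and every finitely generated field $L$ of
characteristic zero, there are only finitely many $L$-isomorphism classes of
hyperbolic curves $Y$ of type $(g,n)$ for which the outer Galois action on
$\Delta_Y(m)$ is trivial.
\end{prop}

\begin{proof}
Take $m_0=r+2$, as in section 4. Let $\mathcal L_m$ be the stack over $\Q$ of
hyperbolic curves $Y$ of type $(g,n)$ equipped with an isomorphism
$\Delta_Y(m)\cong\pi/\pi^{(m)}$, taken modulo inner automorphisms. This is a
Teichm\"uller level structure as in \cite[\S5]{DM}. It is finite \'etale over
$[\mathcal M_g^n/S_n]$. Over $\C$ it is a finite disjoint union of copies of
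$\Gamma(m)\backslash\mathcal T$. As $\Gamma(m)$ is torsion-free,
$\mathcal L_m$ is a quasi-projective scheme and a fine moduli space.

A curve as in the statement is the fiber of the universal curve over a point of
$\mathcal L_m(L)$. It suffices to show that this set is finite, and for this we
may replace $L$ by a finite extension.

The geometric components of the normalization of $\Mb_g^n/S_n$ in
$\mathcal L_m$ are models of $Z$ over $\overline\Q$. Let $Z_0$ be one of them.
The scheme of morphisms $Z_0\to\mathcal A_{\overline\Q}$ is locally of finite
type, and the finite morphisms form an open subscheme. That subscheme has a
complex point by Proposition \ref{prop:finite}, so it has a
$\overline\Q$-point. After enlarging $L$, we may thus assume that $Z_0$ and a
finite morphism $P_0\colon Z_0\to\mathcal A$ are defined over $L$.

Choose a domain $R$, finitely generated and smooth over $\Z$, with fraction
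field $L$. After localizing $R$, the variety $Z_0$ extends to a projective
$R$-scheme. We may also assume that the polarized abelian scheme defined by
$P_0$ extends to this model. By the valuative criterion, any $z\in Z_0(L)$
extends over each height one prime of $R$. Hence the abelian variety $P_0(z)$
has good reduction at all of these primes.

By Theorem \ref{thm:faltings} only finitely many polarized abelian varieties
arise in this way. Each has finitely many level structures. So $P_0(Z_0(L))$ is
finite, and therefore $Z_0(L)$ is finite.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:anab}}

For $m\geq1$, let $\mathcal S_m$ be the set of $K$-isomorphism classes of
hyperbolic curves $Y$ admitting an equivariant isomorphism
$\Delta_X(m)\to\Delta_Y(m)$. These sets decrease with $m$ and contain $X$.

We claim that $\mathcal S_m$ is finite for large $m$. A curve in
$\mathcal S_1$ has the same first Betti number as $X$, so only finitely many
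types $(g,n)$ occur. Take $m$ at least as large as the integer $m_0$ of
Proposition \ref{prop:points} for each of them. Let $L/K$ be the finite Galois
extension cut out by the outer action on $\Delta_X(m)$. For
$Y\in\mathcal S_m$, the outer action of $\Gal(\overline K/L)$ on $\Delta_Y(m)$
is trivial. So there are finitely many possibilities for $Y_L$. The $K$-forms
of $Y_L$ are classified by $H^1(\Gal(L/K),\Aut_L(Y_L))$, which is finite
because both groups are. This proves the claim.

Now let $Y$ belong to every $\mathcal S_m$. The equivariant isomorphisms
$\Delta_X(m)\to\Delta_Y(m)$ form an inverse system of nonempty finite sets. An
element of its limit is an isomorphism $\Delta_X\to\Delta_Y$. By compactness,
an automorphism of $\Delta_X$ which is inner on every $\Delta_X(m)$ is inner.
So this isomorphism is equivariant, and $Y\cong X$ by Theorem
\ref{thm:mochizuki}. A decreasing sequence of finite sets stabilizes. Hence
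$\mathcal S_m=\{X\}$ for large $m$.

For the second assertion we may now assume that $Y=X$. Let $G_m$ be the
centralizer of the image of the Galois group in $\Out(\Delta_X(m))$. By Theorem
\ref{thm:mochizuki} we have $\varprojlim G_m=\Aut_K(X)$. The groups $G_m$ are
finite, so for large $m$ the image of $G_m$ in $G_{m_1}$ equals the image of
the limit. \qed

\section{Quantum representations and the Shafarevich conjecture}

\subsection{Two infinite images}

Let $p\geq5$ be odd. We use the $SO(3)$ theory of \cite{BHMV} at a primitive
$2p$-th root of unity $A$, as recalled in \cite[\S3]{EF1}. The colors are
$0,2,\ldots,p-3$. A triple of colors is admissible if it satisfies the triangle
inequalities and has sum at most $2p-4$.

A surface $S$ whose ends are colored by $\mathbf c$ has a space of conformal
blocks $W(S,\mathbf c)$. It has a basis indexed by the admissible colorings of
a pants decomposition. It carries a projective representation
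$\rho_{S,\mathbf c}$ of $\PMod(S)$ preserving a nondegenerate Hermitian form.
Ends of color $0$ may be filled in. Cutting along a multicurve expresses
$W(S,\mathbf c)$ as a direct sum, over colorings of the multicurve, of tensor
products of the spaces of the pieces. A Dehn twist acts by $A^{j(j+2)}$ on the
summand where its curve has color $j$.

Different choices of $A$ give Galois conjugate representations, and one choice
is unitary. So these representations are semisimple, and finiteness of the
image of a subgroup does not depend on $A$.

Statements of the following kind go back to \cite{Fu,Ma}. We include a proof
for the colors that we need.

\begin{lem}\label{lem:infinite}
The following groups have infinite image:
\begin{enumerate}
\item $\PMod(\Sigma_0^4)$, with all colors equal to $2$;
\item the point pushing subgroup
$\ker(\PMod(\Sigma_0^5)\to\PMod(\Sigma_0^4))$, with all colors equal to $2$;
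\item $\PMod(\Sigma_1^1)$, with color $p-5$, provided that $p\geq7$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\alpha$ surround the first and second punctures, and $\beta$ the
second and third. The eigenvalues of $T_\alpha$ are $1$, $A^8$ and, if
$p\geq7$, $A^{24}$. So the eigenvalue $1$ is simple. Its eigenvector $v$
consists of two arcs of color $2$ avoiding the disk bounded by $\alpha$. Let
$w$ be the analogous vector for $\beta$. Up to a nonzero factor, the Gram
matrix of $v,w$ is
\[
\begin{pmatrix}\nu^2&\nu\\ \nu&\nu^2\end{pmatrix},\qquad \nu=A^4+1+A^{-4}.
\]
Choose $A$ with $A^4=\exp(\pi i(p-1)/p)$. Then $\nu=1-2\cos(\pi/p)$ lies in
$(-1,0)$, and the matrix is indefinite.

Suppose that the projective image is finite. Then the two twists also preserve
a positive definite form. The self-adjoint operator comparing the two forms
commutes with both twists, so $v$ and $w$ are eigenvectors of it. They are not
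orthogonal, so their eigenvalues agree. The two forms are then proportional on
the span of $v,w$, which is a contradiction.

(2) The subgroup pushing the fifth puncture contains the twists along curves
surrounding $\{1,5\}$ and $\{2,5\}$. Modulo boundary twists, these generate the
pure mapping class group of the four-holed sphere cut off by a curve
surrounding $\{1,2,5\}$. The summand where this curve has color $2$ is nonzero,
as $(2,2,2)$ is admissible. Now apply (1).

(3) A nonseparating curve can be given exactly the even colors between
$(p-5)/2$ and $(p+1)/2$. There are two of them, $a$ and $a+2$. The ratio of the
eigenvalues of its twist is $A^{4a+8}=A^{\pm2}$, which has order $p$. So the
image of $SL_2(\Z)$ in $PGL_2(\C)$ is generated by two elements of odd order
$p\geq7$. A finite subgroup of $PGL_2(\C)$ with this property is cyclic. This
is impossible, since the abelianization of $SL_2(\Z)$ has order $12$.
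\end{proof}

\subsection{Null curves}

Let $\varrho$ be the direct sum of the adjoint representations of the
$\rho_{\Sigma,\mathbf c}$, over all colorings $\mathbf c$ of the punctures. It
is a semisimple linear representation of $\pi_1(\MMb_g^n[p])$. Choose a normal
subgroup $\Gamma_1$ of finite index whose image is torsion-free. Let $Y$ be the
moduli space of the corresponding finite \'etale cover. It is a projective
variety with quotient singularities, and a Galois ramified cover of $\Mb_g^n$.
The isotropy groups in $\Gamma_1$ are killed by $\varrho$, so
$\varrho|_{\Gamma_1}$ factors through $\pi_1(Y)$.

Apply Theorem \ref{thm:eys} to $Y$, in the rank of $\varrho$. We call an
irreducible curve $B\subset\Mb_g^n$ \emph{null} if the curves above it are
contracted by $sh\colon Y\to Sh$. The subgroup $H$ is characteristic, so the
Galois group of $Y$ acts on $Sh$. An invariant ample class on $Sh$ gives a nef
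class $D$ on $\Mb_g^n$. By construction, $B$ is null if and only if
$D\cdot B=0$.

Let $B$ be an irreducible curve whose general point is obtained by pinching a
multicurve $\underline\alpha$. Let $S$ be a component of the complement of a
neighborhood of $\underline\alpha$. Over a Zariski open subset of a finite
cover of $B$, the surface $S$ defines a family of smooth pointed curves. We
call it the \emph{family attached to $S$}.

A coloring of the ends of $S$ is \emph{extendable} if the punctures outside $S$
can be colored so that $\Sigma\setminus S$ has a nonzero space of conformal
blocks. A curve of $\underline\alpha$ with $S$ on both sides contributes an
annulus to $\Sigma\setminus S$.

\begin{lem}\label{lem:restrict}
If $B$ is null and $\mathbf c$ is extendable, then the monodromy group of the
family attached to $S$ has finite image under $\rho_{S,\mathbf c}$.
\end{lem}

\begin{proof}
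The local system $\varrho$ has finite monodromy along the curves above $B$,
since $H\subset\ker\varrho$. Pass to an open subset $B^\circ$ of a finite cover
of $B$, on which this monodromy is trivial and the components and the branches
at the nodes are labeled.

Smoothing the nodes pushes a loop of $B^\circ$ into the moduli space of smooth
curves. The result is a mapping class $f$ preserving each curve of
$\underline\alpha$ and its two sides. It is well defined up to twists along
$\underline\alpha$, and its restriction to $S$ is the monodromy of the loop.
These twists generate a finite subgroup of $\pi_1(\MMb_g^n[p])$. So the group
of all such $f$ has finite image under $\varrho$. For a suitable coloring of
the punctures, it preserves a nonzero summand
$W(S,\mathbf c)\otimes W(\Sigma\setminus S,\mathbf c')$ and acts on it factor
by factor. Its projective action on the first factor is therefore finite.
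\end{proof}

We say that a component of $\Sigma\setminus S$ is \emph{bare} if it has genus
zero and contains no puncture. The ends of $S$ adjacent to one bare component
form a \emph{block}. A block has at least two elements, because no component of
$\Sigma\setminus S$ is a disk. A set $I$ of ends of $S$ is \emph{allowed} if it
meets no block in exactly one element. Unions of allowed sets are allowed, and
so is the set of all ends.

\begin{lem}\label{lem:extendable}
If $I$ is allowed, the coloring equal to $2$ on $I$ and to $0$ elsewhere is
extendable. If $S$ has type $(1,1)$ and $p\geq7$, the color $p-5$ is
extendable.
\end{lem}

\begin{proof}
The triples $(0,0,0)$, $(0,2,2)$ and $(2,2,2)$ are admissible. Hence a
connected surface with $k$ ends of color $2$, and all others of color $0$, has
a nonzero space unless its genus is zero and $k=1$. For a component of
$\Sigma\setminus S$ containing a puncture, we avoid this exception by the
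choice of the color of that puncture. For bare components it is excluded by the
hypothesis.

In the second statement, $\Sigma\setminus S$ is empty, or is connected with one
boundary circle. If it contains a puncture, color that puncture by $p-5$ and
the others by $0$. Otherwise it has positive genus, and its space contains the
two-dimensional one of Lemma \ref{lem:infinite}(3).
\end{proof}

The monodromy along an F-curve has finite index in the pure mapping class group
of the varying component. The three lemmas above therefore give the following.

\begin{coro}\label{cor:F}
The class $D$ has positive degree on every spherical F-curve. If $p\geq7$, it
has positive degree on every F-curve.
\end{coro}

\begin{prop}\label{prop:null}
If $p\geq7$, there is no null curve. If $p=5$, only components of type $(1,1)$
can vary along a null curve.
\end{prop}

\begin{proof}
Let $B$ be null. Lift it to a curve $B'$ meeting the interior of the product
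$\prod_S\Mb_{h(S)}^{s(S)}$ which parametrizes the closure of its stratum. Here
$(h(S),s(S))$ is the type of $S$. The factors have vanishing first Betti
number, so the pull-back of $D$ is numerically a sum of classes $D_S$ coming
from the factors.

Each $D_S$ is nef, being the restriction of $D$ to a slice. We may take the
other coordinates of the slice to be maximally degenerate curves. Then F-curves
of the slice map to F-curves of $\Mb_g^n$, so Corollary \ref{cor:F} holds for
$D_S$. Since $D\cdot B=0$, each $D_S$ has degree zero on the projection of
$B'$.

\emph{Components of positive genus.} Let $S$ have type $(h,s)$ with $h\geq1$.
If $(h,s)=(1,1)$ and $p\geq7$, then $D_S$ is ample. Suppose that
$(h,s)\neq(1,1)$. We check that neither exception in Theorem \ref{thm:gkm}
occurs.

For $h\geq2$, the map forgetting a point contracts the spherical F-curves whose
varying component carries that point. For $h=1$, choose $i\in I$ and $j\in J$.
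There is a spherical F-curve whose varying component carries both $i$ and $j$.
It is contracted by both projections. In either case $D_S$ would vanish on a
spherical F-curve, which it does not.

Thus $D_S$ is positive on every curve meeting the interior. It follows that the
family attached to $S$ has constant moduli.

\emph{Components of genus zero.} We regard the ends of $S$ as distinct points
of $\mathbb P^1$ depending on a parameter in $B'$. Lemmas \ref{lem:infinite},
\ref{lem:restrict} and \ref{lem:extendable} have two consequences.
\begin{enumerate}
\item[(a)] An allowed set of four points has constant cross-ratio. Otherwise
its monodromy would have finite index in $\PMod(\Sigma_0^4)$.
\item[(b)] If four points in an allowed set of five are constant, then so is
the fifth. Otherwise the monodromy would have finite index in the point pushing
subgroup.
\end{enumerate}
If $S$ has at most four ends, we are done by (a). Suppose that it has at least
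five. Partition the ends into the blocks and one further class, consisting of
the ends in no block. Two points in the same class form an allowed set, and at
most one class is a singleton. So there are two disjoint allowed pairs
$\{a,a'\}$ and $\{b,b'\}$. Let $I_0$ be their union. By (a), we can choose the
coordinate on $\mathbb P^1$ so that the points of $I_0$ are constant.

Let $z$ be another end. If $I_0\cup\{z\}$ is allowed, then $z$ is constant by
(b). If not, $z$ lies in a block disjoint from $I_0$. Pick a second element
$z'$ of that block. By (a), the cross-ratios of $(a,a',z,z')$ and
$(b,b',z,z')$ are constant. This means that
\[
z'=\sigma_a(z)=\sigma_b(z),
\]
where $\sigma_a$ and $\sigma_b$ are constant nontrivial M\"obius
transformations with fixed points $\{a,a'\}$ and $\{b,b'\}$ respectively. They
are distinct, since their fixed points differ. So $z$ is a fixed point of
$\sigma_b^{-1}\sigma_a\neq1$, and is again constant.

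Hence no component varies, with the possible exception of those of type $(1,1)$
when $p=5$. Since some component varies along $B$, the proposition follows.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:stein}}

Let $p\geq7$. By Proposition \ref{prop:null}, $sh$ contracts no curve. The
holomorphically convex space $Y_H$ thus contains no compact analytic subset of
positive dimension, and is Stein.

Suppose that $p$ divides all the entries of $\mathbf k$. The natural map
$\MMb_g^n[\mathbf k]\to\MMb_g^n[p]$ induces maps
\[
\Mt_g^n[\mathbf k]\to\Mt_g^n[p]\to Y_H\to\Mb_g^n .
\]
The isotropy groups of $\MMb_g^n[\mathbf k]$ are finite. So over a small
neighborhood of any point of $\Mb_g^n$, every connected component of
$\Mt_g^n[\mathbf k]$ is a finite ramified cover. The map to $Y_H$ therefore
satisfies the hypothesis of Theorem \ref{thm:lebarz}, and
$\Mt_g^n[\mathbf k]$ is Stein.

\smallskip

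Now let $p=5$. The group $SL_2(\Z)/\langle\langle T^5\rangle\rangle$ is finite,
as its image modulo the center of $SL_2(\Z)$ is the triangle group $(2,3,5)$.
This settles the type $(1,1)$, which we exclude from now on.

An \emph{elliptic tail} of a stable curve is an unmarked connected subcurve of
arithmetic genus one meeting the rest in a single node. For $x\in\Mb_g^n$, let
$E_x$ be the set of stable curves obtained from $x$ by replacing its elliptic
tails by arbitrary ones. These sets partition $\Mb_g^n$. By Proposition
\ref{prop:null}, each null curve lies in one of them. Any two points of a fiber
of $sh$ are joined by a chain of curves in that fiber. Hence each fiber of $sh$
lies over a single $E_x$.

Let $\mathcal E_x$ be the reduced preimage of $E_x$ in $\MMb_g^n[5]$, and let
$t$ be the number of tails of $x$. In the standard local coordinates,
$\mathcal E_x$ is the linear subspace on which all coordinates vanish except
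one for each tail. So it is smooth. Labeling the tails and rigidifying the rest
of the curve gives a finite \'etale cover of $\mathcal E_x$. This cover is a
gerbe over $(\MMb_1^1[5])^t$ with finite group, coming from the roots of the
parameters of the remaining nodes. Therefore $\pi_1(\mathcal E_x)$ is finite,
and the preimage of $E_x$ in $\Mt_g^n[5]$ has compact connected components.

It follows that the fibers of $F\colon\Mt_g^n[5]\to Sh$ have compact connected
components. Fix such a component, over a point $y$. For a small connected
neighborhood $U$ of $y$, the component of $F^{-1}(U)$ containing it is proper
over $U$. Since $sh^{-1}(U)$ is connected, $\Gamma_1$ permutes the components
of $F^{-1}(U)$ transitively. So all of them are proper over $U$.

Their Stein factorizations glue to a proper holomorphic map
$\Mt_g^n[5]\to S'$, where each component of $S'$ over $U$ is finite over $U$.
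The induced map from $S'$ to the Cartan--Remmert reduction of $Y_H$ satisfies
the hypothesis of Theorem \ref{thm:lebarz}. Thus $S'$ is Stein, and
$\Mt_g^n[5]$ is holomorphically convex. \qed

\medskip

We obtain a version in any dimension of the Steinness statement of \cite{EF1}
for Bogomolov--Katzarkov surfaces.

\begin{coro}
Let $p\geq7$ be odd. Suppose that a normal projective variety $X$ admits a
morphism to $\MMb_g^n[p]$ whose composition with the map to $\Mb_g^n$ is
finite. Then the universal covering space of $X$ is Stein.
\end{coro}

\begin{proof}
The morphism lifts to a map from the universal covering space of $X$ to
$\Mt_g^n[p]$. This map satisfies the hypothesis of Theorem \ref{thm:lebarz}.
\end{proof}

\subsection{Concluding remarks}\label{sec:remarks}

Theorem \ref{thm:anab} is a global statement. Let $K$ be an $\ell$-adic field
and $(g,n)\neq(0,3)$. The curves $Y$ of type $(g,n)$ with an equivariant
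isomorphism $\Delta_X(m)\to\Delta_Y(m)$, taken modulo inner automorphisms, are
the $K$-points of a twist of $\mathcal L_m$. This twist is smooth of positive
dimension and has a point given by $X$. So it has infinitely many $K$-points,
and no finite level determines $X$.

The level $m_0$ of Proposition \ref{prop:points} depends only on $g$, $n$ and
$\ell$. The level $m$ of Theorem \ref{thm:anab} depends on $X$, and we give no
bound for it. We do not know whether a single $m$ works for all curves of a
given type over $K$. That would be a nonabelian analogue of the Frey--Mazur
conjecture.

Theorem \ref{thm:stein} does not cover all weights. It leaves out the even
exponents whose odd part is at most $5$. It also says nothing about weight
vectors with coprime entries, for which neither of the two families of local
systems used here is available.

\begin{thebibliography}{99}

\bibitem{ACV} D.~Abramovich, A.~Corti and A.~Vistoli, \emph{Twisted bundles and
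admissible covers}, Comm. Algebra 31 (2003).

\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of
algebraic curves, II}, Springer, 2011.

\bibitem{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel,
\emph{Topological quantum field theories derived from the Kauffman bracket},
Topology 34 (1995).

\bibitem{BPS} M.~Boggi, A.~Putman and N.~Salter, \emph{Generating the homology
of covers of surfaces}, Bull. London Math. Soc. 56 (2024).

\bibitem{BK} F.~Bogomolov and L.~Katzarkov, \emph{Complex projective surfaces
and infinite groups}, Geom. Funct. Anal. 8 (1998).

\bibitem{Co} M.~Cornalba, \emph{On the projectivity of the moduli spaces of
curves}, J. Reine Angew. Math. 443 (1993).

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$
and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space
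of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem{DYK} Y.~Deng, K.~Yamanoi and L.~Katzarkov, \emph{Reductive Shafarevich
conjecture}, arXiv:2306.03070.

\bibitem{Ey1} P.~Eyssidieux, \emph{Sur la convexit\'e holomorphe des
rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique
complexe}, Invent. Math. 156 (2004).

\bibitem{Ey2} P.~Eyssidieux, \emph{Orbifold K\"ahler groups and the Shafarevich
conjecture for Hirzebruch's covering surfaces with equal weights},
arXiv:1611.09178.

\bibitem{EF1} P.~Eyssidieux and L.~Funar, \emph{Orbifold K\"ahler groups
related to mapping class groups}, arXiv:2112.06726.

\bibitem{EF2} P.~Eyssidieux and L.~Funar, \emph{Algebro-geometric subgroups of
mapping class groups}, arXiv:2503.22470.

\bibitem{Fa} G.~Faltings, \emph{Complements to Mordell}, Chapter VI of
G.~Faltings and G.~W\"ustholz (eds.), \emph{Rational points}, Vieweg, 1984.

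\bibitem{Fu} L.~Funar, \emph{On the TQFT representations of the mapping class
groups}, Pacific J. Math. 188 (1999).

\bibitem{GKM} A.~Gibney, S.~Keel and I.~Morrison, \emph{Towards the ample cone
of $\overline M_{g,n}$}, J. Amer. Math. Soc. 15 (2002).

\bibitem{Kl} A.~Klukowski, \emph{Simple closed curves, non-kernel homology and
Magnus embedding}, preprint, 2023.

\bibitem{KS} T.~Koberda and R.~Santharoubane, \emph{Quotients of surface groups
and homology of finite covers via quantum representations}, Invent. Math. 206
(2016).

\bibitem{Ko} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic
varieties}, Invent. Math. 113 (1993).

\bibitem{LB} P.~Le Barz, \emph{\`A propos des rev\^etements ramifi\'es
d'espaces de Stein}, Math. Ann. 222 (1976).

\bibitem{MP} J.~Malestein and A.~Putman, \emph{Simple closed curves, finite
covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$}, Duke Math. J.
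168 (2019).

\bibitem{Ma} G.~Masbaum, \emph{An element of infinite order in
TQFT-representations of mapping class groups}, Contemp. Math. 233 (1999).

\bibitem{Mo} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of
curves}, Invent. Math. 138 (1999).

\bibitem{Na} H.~Nakamura, \emph{Galois rigidity of the \'etale fundamental
groups of punctured projective lines}, J. Reine Angew. Math. 411 (1990).

\bibitem{OAI} OpenAI, \emph{A surface counterexample to Shafarevich holomorphic
convexity}, preprint, September 2026, github.com/openai/math.

\bibitem{Ta} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves},
Compositio Math. 109 (1997).

\bibitem{Ya} N.~Yamaguchi, \emph{The geometrically $m$-step solvable
Grothendieck conjecture for affine hyperbolic curves over finitely generated
fields}, J. London Math. Soc. 109 (2024).

\end{thebibliography}

\end{document}
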